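\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{On loops in critical percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that critical Bernoulli bond percolation on $\Z^d$ has macroscopic self-avoiding loops in every dimension $d\ge2$, without any hypothesis on the critical behaviour. The probability that $[-n,n]^d$ contains an open self-avoiding loop of diameter at least $n$ is bounded from below on a set of scales that meets $[N,N^C]$ for all large $N$. Moreover, the largest open loop in $[-N,N]^d$ almost surely has diameter $N^{1-o(1)}$ as $N\to\infty$ through all the integers. Carpenter and Werner had obtained macroscopic loops for $d\ge7$ under the mean-field two-point estimate. Our argument uses no estimate on the two-point function and is the same in all dimensions.
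\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}

Look at critical bond percolation on $\Z^d$ inside a large box. In every dimension, with probability bounded away from zero, one finds an open path whose diameter is comparable to the size of the box. The reason is soft and classical: if such paths were very unlikely at a single scale, then a renormalization argument would show that the model is subcritical \cite{K}. This paper is about the corresponding question for loops. Does criticality by itself force open paths to close up on the macroscopic scale, or could there be a dimension in which all large clusters are trees decorated with small loops?

Two regimes are well understood. In the plane, macroscopic loops are provided by the Russo--Seymour--Welsh theory (see \cite{G}). In high dimensions, large clusters proliferate \cite{Ai}, and a typical one does become a tree in the scaling limit \cite{BH,CCHS}. Carpenter and Werner \cite{CW} discovered that macroscopic loops exist there nonetheless. They assume that $d\ge7$ and that
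\begin{equation}\label{tpe}
P[x\lra y]\asymp|x-y|^{2-d},
\end{equation}
which is known for $d\ge11$ \cite{H,FH}. They show that some of the roughly $N^{d-6}$ large clusters in a box of size $N$ contain a macroscopic loop, and that the number of these exceptional clusters is tight. Related results are in \cite{LW} for cable-graph loop-soups and in \cite{HS} for high-dimensional tori.

The first of these proofs relies on planarity. The second relies on the sharpness of diagrammatic bounds, which is not expected when $d\le6$. In general dimension, one can chain the point-to-point bounds of \cite{Ce,BD} with Harris' inequality, but this only produces a loop with a probability that is a negative power of the scale. The tightness result of \cite{CW} also shows that a proof valid in all dimensions has no room to spare: it has to detect a bounded number of clusters among polynomially many.

We give such a proof. It shows that \emph{in every dimension, critical percolation has macroscopic loops at infinitely many scales, and loops of almost macroscopic size at every scale}. As far as we know, this is new in each dimension $d\ge4$ in which \eqref{tpe} is not available. This includes $d=4,5,6$, where \eqref{tpe} is not expected to hold.

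There has been rapid progress on critical percolation since the proof of the inequality conjectured by Kozma and Nitzan \cite{KN}, which gives $\theta(p_c)=0$ in all dimensions (see \cite{Go} for an account and attributions). We mention \cite{Poly} on the polynomial decay of the one-arm probability and \cite{QM} on quasi-multiplicativity for $d=3$. None of this is used here. The three-dimensional work may well give more about loops than we do when $d=3$, and we claim no priority in that dimension.

\subsection{Precise setup and main statements}

Throughout, $d\ge2$ is arbitrary and $P$ is the law of nearest-neighbour bond percolation on $\Z^d$ with parameter $p_c\in(0,1)$. Distances and diameters refer to the supremum norm $|\cdot|$. We write $\Lambda_n(z)=\{x:|x-z|\le n\}$, $\Lambda_n=\Lambda_n(0)$ and $\partial\Lambda_n=\{x:|x|=n\}$. \textbf{Paths and loops never visit a site twice.} In particular, each open loop is contained in a loop-cluster in the sense of \cite{CW}. Let $\Delta_n$ be the largest diameter of an open loop contained in $\Lambda_n$ (zero if there is none), and put
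\[
q(n):=P[\Delta_n\ge n].
\]

\begin{theorem}[Macroscopic loops in every dimension]\label{main1}
There exist $c=c(d)>0$ and $C=C(d)<\infty$ such that for all large $N$, one has $q(n)\ge c$ for some $n\in[N,N^C]$.
\end{theorem}

The gaps between good scales can be made much shorter at the price of a logarithmic factor.

\begin{theorem}[Large loops near every scale]\label{main2}
For every $\beta>0$ and all large $N$, one has $q(n)\ge(\log N)^{-3d-6}$ for some $n\in[N^{1-\beta},N]$.
\end{theorem}

\begin{corollary}\label{cor}
In every dimension $d\ge2$:
\begin{enumerate}
\item[(a)] Almost surely, $\limsup_{N\to\infty}\Delta_N/N\ge1/3$ and $\lim_{N\to\infty}\log\Delta_N/\log N=1$.
\item[(b)] For all $k\ge1$ and $\eta>0$, there exists $a>0$ such that for infinitely many $N$, the box $\Lambda_N$ contains $k$ disjoint open loops of diameter at least $aN$ with probability at least $1-\eta$.
\item[(c)] The probability that the origin lies on an open loop of diameter at least $n$ in the half-space $\{x_1\ge0\}$ is at least $n^{-d-o(1)}$ as $n\to\infty$, and at least $cn^{-d}$ for infinitely many $n$.
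\end{enumerate}
\end{corollary}

Under \eqref{tpe} and $d\ge7$, the probability in (c) is at most $Cn^{-d}$ \cite{CW}, so the exponent cannot be improved in general. Our conclusions are weaker than those of \cite{CW} in two respects: we do not obtain a constant lower bound at all scales, and we do not prove tightness. We return to this in Section~\ref{Sfurther}.

Here is the idea of the proof. Label each cluster that crosses a large annulus by its two ends. Keep the configuration near the two boundaries and resample a part of the middle. If there are about $m$ crossing clusters, then about $m^2$ labels are available and each sample uses about $m$ of them. By Cauchy--Schwarz, the expected number of labels used by both samples is at least of order one, \emph{whatever the value of $m$}. This is why the dimension plays no role.

A label that is used twice is realized either along two different routes or twice along the same route. In the first case, an inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK} puts both routes in a single sample, where they form a loop (Section~\ref{Sroutes}). The second case is negligible unless some connection across an annulus is likely given its surroundings (Section~\ref{Ssecond}). Finally, we show in two different ways that such likely connections also force loops (Sections~\ref{Szoom} and~\ref{Strans}).

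Closing up two walks that have the same endpoints is an old idea. It goes back at least to Hammersley's work on self-avoiding polygons \cite{Ha2}, and it underlies Moore-type bounds in graph theory \cite{AHL}. Selecting a regular scale by the pigeonhole principle is also standard. The argument of Section~\ref{Strans}, which plays translation invariance against low density, is loosely in the spirit of Lieb, Schultz and Mattis \cite{LSM}.

\section{Review of some existing estimates and related facts}

An edge is \emph{inside} a set $U\subset\Z^d$ if both its endpoints are in $U$, and \emph{percolation in $U$} uses only these edges. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. Apart from the Harris and BK inequalities (see \cite{G}), the two theorems rely on the following three results.

\subsection{A conditional correlation inequality}

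\begin{lemma}[{\cite[Theorem 1.2]{BHK}}]\label{Lbhk}
Let $\nu$ be independent bond percolation on a finite graph, with arbitrary edge probabilities. Let $u$ be a vertex and $Y$ a set of vertices not containing $u$. Let $O$ and $O'$ be events of the form ``some path in a given family of paths starting from $u$ is open''. Then
\[
\nu[O,\ u\nlra Y]\ \nu[O',\ u\nlra Y]\le\nu[O\cap O',\ u\nlra Y].
\]
\end{lemma}

The theorem of \cite{BHK} is stronger, since it has an additional factor $\nu[u\nlra Y]$ on the right.

\subsection{Two bounds on arm probabilities}

\begin{lemma}[\cite{Ha1}; see also \cite{DCT}]\label{Lham}
For all $n\ge1$, one has $P[0\lra\partial\Lambda_n]\ge cn^{1-d}$.
\end{lemma}

\begin{lemma}[\cite{BGN}]\label{Lbgn}
The probability that $0$ is connected to $\partial\Lambda_n$ in the half-space $\{x_1\ge0\}$ tends to $0$ as $n\to\infty$.
\end{lemma}

\subsection{Counting loops}

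Let $\ell(r,N)$ be the expectation of the maximal number of vertex-disjoint open loops of diameter at least $r$ in $\Lambda_N$. It bounds the probability that there is such a loop. For percolation in any subset of $\Lambda_N$, it also bounds the expected number of clusters that contain one.

\begin{lemma}\label{Lcount}
Let $8\le r\le N$ be integers. If $q(n)\le\eps\le1/2$ for all $n\in[r,2N]$, then $\ell(r,N)\le C\eps(N/r)^d$.
\end{lemma}

\begin{proof}
Let $n_0=r$ and $n_{i+1}=\lceil3n_i/2\rceil$. A loop in $\Lambda_N$ with diameter in $[n_i,n_{i+1})$ is contained in one of at most $C(N/n_i)^d$ boxes $\Lambda_{n_i}(z)$ with $z\in\lfloor n_i/4\rfloor\Z^d$. By the BK inequality, the expected maximal number of disjoint open loops of diameter at least $n_i$ in such a box is at most $\sum_{j\ge1}\eps^j\le2\eps$. Now sum over those $i$ for which $n_i\le2N$.
\end{proof}

\section{Open paths in clusters without large loops}\label{Sroutes}

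In this section we consider percolation in a finite set $U$, and we fix an integer $r\ge2$.

\subsection{Joints and routes}

\medbreak\noindent
{\sc Definition.} \emph{A cluster is $r$-thin if all its open loops have diameter less than $r$. An interior vertex $w$ of a path $\gamma$ is an $r$-joint of $\gamma$ if no open loop of diameter less than $r$ contains both edges of $\gamma$ at $w$. For $Z\subset U$, the $Z$-route of $\gamma$ is the ordered list of its $r$-joints that lie in $Z$.}
\medbreak

We omit $r$ when it is clear. Let $Z^{(r)}$ be the set of points of $U$ at distance less than $r$ from $Z$. The $Z$-route of a given path depends only on the states of the edges inside $Z^{(r)}$. Joints are thus defined locally, but in a thin cluster they have a global meaning.

\begin{lemma}\label{Ljoints}
Let $\gamma$ be an open path from $u$ to $v$ in a thin cluster.
\begin{enumerate}
\item[(a)] The joints of $\gamma$ are the vertices, other than $u$ and $v$, that lie on every open path from $u$ to $v$. All these paths visit them in the same order, and so have the same $Z$-route.
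\item[(b)] Every subpath of $\gamma$ of diameter at least $r$ has a joint in its interior.
\end{enumerate}
\end{lemma}

\begin{proof}
By thinness, $w$ is a joint exactly when the two edges of $\gamma$ at $w$ lie on no common open loop. This means that the two parts of $\gamma\setminus\{w\}$ are not connected without using $w$, or equivalently that $w$ separates $u$ from $v$. Suppose that a joint $w$ precedes a joint $w'$ on $\gamma$ but follows it on another open path $\gamma'$. Following $\gamma$ up to $w$ and then $\gamma'$ would connect $u$ to $v$ without using $w'$, which is impossible. This proves (a).

In any graph, being equal or lying on a common loop is an equivalence relation on edges, whose classes are the blocks. If a subpath has no joint in its interior, then any two of its edges therefore lie on a common open loop. Any two of its vertices are then at distance less than $r$. This proves (b).
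\end{proof}

\subsection{Two possible routes create a loop}

Fix distinct $u,v\in U$ and sets $Z\subset U$ and $Y\subset U\setminus\{u\}$. We partition the event $\{u\lra v,\ u\nlra Y\}$ as follows. The part on which the cluster of $u$ is not thin is called $L$. The part on which it is thin and the open paths from $u$ to $v$ have $Z$-route $\rho$ is called $T_\rho$.

\begin{lemma}\label{Ltwo}
Let $\nu$ be a product measure under which the edges inside $Z^{(r)}$ are deterministic. Then
\[
\sum_{(\rho,\rho'):\,\rho\ne\rho'}\nu[T_\rho]\,\nu[T_{\rho'}]\le4\nu[L].
\]
\end{lemma}

\begin{proof}
Under $\nu$, each path has a deterministic $Z$-route. Give each route a sign, and let $O_\pm$ be the event that some open path from $u$ to $v$ has a route of sign $\pm$. By Lemma~\ref{Ljoints}(a), the event $O_+\cap O_-\cap\{u\nlra Y\}$ is contained in $L$. Lemma~\ref{Lbhk} therefore gives
\[
\Big(\sum_{\rho\text{ of sign }+}\nu[T_\rho]\Big)\Big(\sum_{\rho'\text{ of sign }-}\nu[T_{\rho'}]\Big)\le\nu[O_+,\ u\nlra Y]\ \nu[O_-,\ u\nlra Y]\le\nu[L].
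\]
Average over independent uniform signs.
\end{proof}

Consequently, when large loops are unlikely, the route can be predicted from the configuration near $Z$.

\begin{lemma}\label{Lpredict}
Let $\nu$ be any product measure, and take $Y=\emptyset$. There is a function $\hat\rho_Z$ of the edges inside $Z^{(r)}$ such that
\[
\nu[\,T_\rho\text{ holds for some }\rho\ne\hat\rho_Z\,]\le2\sqrt{\nu[L]}.
\]
\end{lemma}

\begin{proof}
Let $\nu'$ be the conditional law given the edges inside $Z^{(r)}$, and let $\hat\rho_Z$ maximize $\nu'[T_\rho]$. Write $\mu$ for this maximum and $s=\sum_\rho\nu'[T_\rho]$. By Lemma~\ref{Ltwo},
\[
(s-\mu)^2\le s^2-s\mu\le s^2-\sum_\rho\nu'[T_\rho]^2\le4\nu'[L].
\]
Take square roots, then expectations, and use Jensen's inequality.
\end{proof}

\subsection{Cells and likely connections}

From now on, a \emph{scale} is a number $16^i$ with $i\ge1$. For a scale $R$ and $z\in\Z^d$, define the \emph{cell}
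\[
A(z,R)=\{2R\le|x-z|\le9R\}
\]
and its two \emph{collars}
\[
A^-(z,R)=\{2R\le|x-z|\le3R\},\qquad A^+(z,R)=\{8R\le|x-z|\le9R\}.
\]
The \emph{gap} $G(z,R)$ is the set of edges inside $\{5R\le|x-z|\le6R\}$. If $Z$ is the union of the two collars, then
\begin{equation}\label{collar}
Z^{(R)}\subset\{R<|x-z|<4R\}\cup\{7R<|x-z|<10R\}.
\end{equation}

\begin{lemma}\label{Lcell}
Suppose that $A(z,R)\subset U$. Let $Z$ be the union of the two collars, let $r=R$, and let $\gamma$ be an open path in a thin cluster.
\begin{enumerate}
\item[(a)] If $\gamma$ starts outside $\Lambda_{9R}(z)$ and meets $\Lambda_{2R-1}(z)$, then its $Z$-route has an entry $y^+\in A^+(z,R)$ that is immediately followed by an entry $y^-\in A^-(z,R)$.
\item[(b)] For any two such consecutive entries, the part of $\gamma$ between $y^+$ and $y^-$ stays in $A(z,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{Ljoints}(b), each time $\gamma$ passes from one side of a collar to the other, it has a joint in that collar. In (a), the path does so first for the outer collar and later for the inner one. In (b), leaving the cell between $y^+$ and $y^-$ would require such a passage, and hence an entry of the route between $y^+$ and $y^-$.
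\end{proof}

The following random variable measures how likely the best connection across the cell is, given its surroundings:
\[
W(z,R):=\max_{y^\pm\in A^\pm(z,R)}P\big[y^+\lra y^-\text{ in }A(z,R)\ \big|\ \text{the edges not in }G(z,R)\big].
\]
It depends only on the edges inside the cell that are not in the gap. We write $W(R)=W(0,R)$.

We will use the following observation three times. Suppose that $P[W(R)\ge w]\ge t>0$, and fix $r$. Averaging over the event $\{W(R)\ge w\}$, we can find a configuration $\sigma$ off the gap and points $u\in A^+(0,R)$, $v\in A^-(0,R)$ such that the conditional law $\nu$ of percolation in $A(0,R)$ given $\sigma$ satisfies
\begin{equation}\label{probe}
\nu[u\lra v]\ge w,\qquad\nu[\text{some open loop has diameter at least }r]\le\ell(r,9R)/t.
\end{equation}

\section{Large loops or likely connections via a second moment bound}\label{Ssecond}

Let $U_N=\{N\le|x|\le64N\}$. Let $m(N)$ be the expected number of clusters of percolation in $U_N$ that \emph{cross} $U_N$, meaning that they meet both $\partial\Lambda_N$ and $\partial\Lambda_{64N}$. Lemma~\ref{Lham} and the size of $\partial\Lambda_N$ give
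\begin{equation}\label{mbounds}
cN^{1-d}\le m(N)\le CN^{d-1}.
\end{equation}

\subsection{The main inequality}

\begin{lemma}\label{Lmain}
There is $C_0=C_0(d)$ with the following property. Let $t\in(0,1)$ and $J\ge1$, and suppose that $R_j=16^{-j}N$ is a scale for $0\le j\le J$. If $P[W(R_j)\ge t]\le t$ for all $j<J$, then
\[
\Big(\frac{m(N)}{m(N/16)}\Big)^2\le C_0(C_0t)^J\,m(N)+C_0\sum_{j=0}^{J-1}(C_0t)^j\,\ell(R_j,64N).
\]
\end{lemma}

\begin{proof}
We work with percolation in $U=U_N$, and we order $\Z^d$ lexicographically.

\medbreak
\emph{Step 1: Labels.} A label is a pair $\xi=(u,v)\in\partial\Lambda_N\times\partial\Lambda_{64N}$. Put
\[
Y_\xi=\{u'\in\partial\Lambda_N:u'<u\}\cup\{v'\in\partial\Lambda_{64N}:v'<v\},\qquad E_\xi=\{u\lra v,\ u\nlra Y_\xi\}.
\]
The labels for which $E_\xi$ holds are in bijection with the crossing clusters.

Call $(z,R)$ \emph{admissible} if $R$ is a scale and $\Lambda_{9R}(z)\subset\{21N\le|x|\le43N\}$. Let $V_\xi(z,R)$ be the event that $E_\xi$ holds and that some open path from $u$ to $v$ meets $\Lambda_{R/4}(z)$. Let $\cF(z,R)$ be the $\sigma$-field generated by the edges that are not inside $\Lambda_{9R}(z)$. Define
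\[
D(R)=\max_{z:\ (z,R)\text{ admissible}}\ \sum_\xi E\Big[P\big[V_\xi(z,R)\,\big|\,\cF(z,R)\big]^2\Big].
\]
The sum is the expected number of labels for which $V_\xi(z,R)$ holds both before and after resampling $\Lambda_{9R}(z)$. In particular, $D(R)\le m(N)$.

\medbreak
\emph{Step 2: A lower bound on $D(N)$.} Cover $\partial\Lambda_{32N}$ by at most $C$ boxes $\Lambda_{N/4}(z)$ with $|z|=32N$. Each of these pairs $(z,N)$ is admissible, and one of them satisfies $\sum_\xi P[V_\xi(z,N)]\ge cm(N)$. Fix this $z$.

Let $n^-$ and $n^+$ be the numbers of crossing clusters for percolation in the annuli $U^-=\{N\le|x|\le20N\}$ and $U^+=\{44N\le|x|\le64N\}$. If $E_\xi$ holds, then $u$ is the least point of $\partial\Lambda_N$ in a crossing cluster of $U^-$, and $v$ is the least point of $\partial\Lambda_{64N}$ in a crossing cluster of $U^+$. The configurations in $U^\pm$ are $\cF(z,N)$-measurable. Hence $P[V_\xi(z,N)\,|\,\cF(z,N)]$ is nonzero for at most $n^-n^+$ labels. By Cauchy--Schwarz and independence,
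\[
(cm(N))^2\le D(N)\,E[n^-]\,E[n^+].
\]
Now cover $\partial\Lambda_{10N}$ by at most $C$ boxes $\Lambda_{N/16}(w)$ with $|w|=10N$. Each crossing cluster of $U^-$ contains a crossing cluster of one of the annuli $w+U_{N/16}\subset U^-$. So $E[n^-]\le Cm(N/16)$. The same bound holds for $n^+$, using $\partial\Lambda_{54N}$. Therefore
\begin{equation}\label{Dlower}
D(N)\ge c\,\big(m(N)/m(N/16)\big)^2.
\end{equation}

\medbreak
\emph{Step 3: Going down one scale.} Let $R=R_j$ with $j<J$. We claim that
\begin{equation}\label{Drec}
D(R)\le16^{2d}\big(6t\,D(R/16)+15\,\ell(R,64N)\big).
\end{equation}
Iterating \eqref{Drec}, and using \eqref{Dlower} and $D(R_J)\le m(N)$, proves the lemma.

Let $(z,R)$ be admissible and put $R'=R/16$. Cover $\Lambda_{R/4}(z)$ by $16^d$ boxes $\Lambda_{R'/4}(z')$ with $z'\in\Lambda_{R/4}(z)$. Then $\Lambda_{9R'}(z')\subset\Lambda_R(z)$, so $(z',R')$ is admissible, and
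\begin{equation}\label{cover}
V_\xi(z,R)\subset\bigcup_{z'}V_\xi(z',R').
\end{equation}
Fix $z'$ and $\xi$. Write $V=V_\xi(z',R')$, $\cF=\cF(z,R)$ and $\cH=\cF(z',R')$. Let $\cG$ be generated by the edges that are neither inside $\Lambda_{9R'}(z')$ nor in $G(z,R)$, so that $\cF\subset\cG\subset\cH$. Partition $E_\xi$ into $L=L_\xi$ and the events $T_\rho$ as in Section~\ref{Sroutes}, where $r=R$, $Y=Y_\xi$ and $Z$ is the union of the collars of $A(z,R)$. Let $T=\bigcup_\rho T_\rho$ and $B=\{W(z,R)\ge t\}$. We treat separately the three parts of
\[
V\subset L\cup(V\cap B)\cup(V\cap T\cap B^c).
\]

For the first part, $E[P[L|\cF]^2]\le P[L]$.

For the second part, note that $B$ is $\cG$-measurable and independent of $\cF$. By the conditional Cauchy--Schwarz inequality,
\[
P[V\cap B\,|\,\cF]^2=E\big[1_B\,P[V|\cH]\,\big|\,\cF\big]^2\le t\,E\big[P[V|\cH]^2\,\big|\,\cF\big].
\]

For the third part, \eqref{collar} shows that Lemma~\ref{Ltwo} applies to $P[\,\cdot\,|\cG]$. Expanding the square gives
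\[
P[V\cap T\,|\,\cG]^2\le\sum_\rho P[V\cap T_\rho\,|\,\cG]^2+4P[L\,|\,\cG].
\]
Suppose that $V\cap T_\rho$ is not empty. By Lemma~\ref{Lcell}, there are two entries $y^\pm\in A^\pm(z,R)$ of $\rho$, which we can choose as a function of $\rho$, such that $T_\rho$ implies
\[
C_\rho=\{y^+\lra y^-\text{ in }A(z,R)\}.
\]
This event is $\cH$-measurable, and $P[C_\rho|\cG]\le W(z,R)$. On $B^c$, Cauchy--Schwarz therefore gives
\[
P[V\cap T_\rho\,|\,\cG]^2=E\big[1_{C_\rho}P[V\cap T_\rho|\cH]\,\big|\,\cG\big]^2\le t\,E\big[P[V\cap T_\rho|\cH]^2\,\big|\,\cG\big].
\]
The events $T_\rho$ are disjoint, so $\sum_\rho P[V\cap T_\rho|\cH]^2\le P[V|\cH]^2$. By Jensen's inequality,
\[
E\big[P[V\cap T\cap B^c\,|\,\cF]^2\big]\le E\big[1_{B^c}P[V\cap T\,|\,\cG]^2\big]\le t\,E\big[P[V|\cH]^2\big]+4P[L].
\]

Together, the three bounds give
\[
E\big[P[V|\cF]^2\big]\le6t\,E\big[P[V|\cH]^2\big]+15P[L_\xi].
\]
Since each cluster has at most one label, $\sum_\xi P[L_\xi]\le\ell(R,64N)$. Summing over $\xi$, and using \eqref{cover} and Cauchy--Schwarz for the sum over $z'$, we obtain \eqref{Drec}.
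\end{proof}

\subsection{A dichotomy}

\begin{lemma}\label{Ldich}
For every $\beta\in(0,1/4]$, there exist $t\in(0,1/2]$ and $\eps>0$ such that for all large $M$, at least one of the following holds:
\begin{enumerate}
\item[(i)] $q(n)\ge\eps$ for some $n\in[M^{1-2\beta},128M]$;
\item[(ii)] $P[W(R)\ge t]\ge t$ for some scale $R\in[M^{1-2\beta},M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=16^{-2d/\beta}$ and choose $t\le1/2$ with $C_0t\le\kappa$. There are at least $\beta\log_{16}M-1$ scales $N$ in $[M^{1-\beta},M]$. By \eqref{mbounds}, the product of the ratios $m(N)/m(N/16)$ over these scales is at least $cM^{2-2d}$. If all the ratios were less than $\kappa$, the product would be at most $\kappa^{-1}M^{-2d}$. So, for large $M$, one of these scales satisfies $m(N)/m(N/16)\ge\kappa$.

For this $N$, let $J$ be maximal with $16^J\le N^\beta$. Then $R_J\ge M^{1-2\beta}$ and $\kappa^J\le\kappa^{-1}N^{-2d}$. If both (i) and (ii) fail, with $\eps\le1/2$, then Lemmas~\ref{Lmain} and~\ref{Lcount} give
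\[
\kappa^2\le C\kappa^{-1}N^{-d-1}+C\eps\sum_{j\ge0}(16^d\kappa)^j.
\]
This is false when $\eps$ is small and $M$ is large.
\end{proof}

It remains to show that alternative (ii) also produces loops.

\section{Proof of Theorem~\ref{main1} by zooming in}\label{Szoom}

When large loops are unlikely, a likely connection is essentially a series of many shorter connections. Many of those must then be much more reliable than the whole. This cannot be repeated indefinitely, because edges can be closed.

\subsection{Likely connections contain likelier ones}

\begin{lemma}\label{Lzoom}
For every $t\in(0,1/2]$, there exist a scale $K$ and $\eps_0>0$ with the following property. If $R$ is a scale with $\ell(R,9KR)\le\eps_0$, and if $0<\eta\le1-t$, then
\[
P[W(KR)\ge1-\eta]\ge t\quad\Longrightarrow\quad P[W(R)\ge1-\eta/2]\ge t.
\]
\end{lemma}

\begin{proof}
Choose $K$ so that $k:=K/32>128/t$. Suppose that the first inequality holds and that the second fails. We work in $U=A(0,KR)$ with $r=R$. Take $\nu$, $u$ and $v$ as in \eqref{probe} for the scale $KR$. Thus $\nu[u\lra v]\ge1-\eta\ge t$, and the $\nu$-probability of an open loop of diameter at least $R$ is at most $\eps_0/t$.

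\medbreak
\emph{Step 1: The connection has a deterministic location.} For $1\le i\le k$, every path from $u$ to $v$ meets the sphere $\{|x|=5KR+(32i-16)R\}$. So there is a point $z_i$ on this sphere such that the event
\[
I_i=\{\text{some open path from $u$ to $v$ meets }\Lambda_R(z_i)\}
\]
satisfies $\nu[I_i]\ge ctK^{-d}$. The boxes $\Lambda_{10R}(z_i)$ are disjoint, and the edges inside them belong to $G(0,KR)$.

Let $I_i'$ be the event that some open path from $u$ to $v$ avoids $\Lambda_{2R-1}(z_i)$. If $I_i$ holds and the cluster of $u$ is thin, then Lemma~\ref{Ljoints} provides a joint in $\Lambda_{2R-1}(z_i)$, so that $I_i'$ fails. Both events are increasing, and Harris' inequality gives $\nu[I_i']\le CK^d\eps_0/t^2$.

Let $\Gamma$ be the event that no open loop has diameter at least $R$ and that no $I_i'$ holds. Put $\delta=t^2/100$, and choose $\eps_0$ so small that $\nu[\Gamma^c]\le\delta t/8$.

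\medbreak
\emph{Step 2: Freezing all but $k$ gaps.} Let $\nu'$ be the conditional law under $\nu$ given the edges not in $\bigcup_iG(z_i,R)$. Consider three conditions on these edges:
\begin{enumerate}
\item $\nu'[u\nlra v]\le\eta/(1-t/2)$;
\item $\nu'[\Gamma^c]\le\delta$;
\item $W(z_i,R)<1-\eta/2$ for at least $k/4$ values of $i$.
\end{enumerate}
By Markov's inequality, (1) holds with probability at least $t/2$, and (2) fails with probability at most $t/8$. Under $\nu$, the variables $W(z_i,R)$ are independent copies of $W(R)$, and each is less than $1-\eta/2$ with probability at least $1/2$. By Chebyshev's inequality, (3) fails with probability at most $4/k\le t/8$.

We can therefore fix a configuration for which all three conditions hold. Since $\eta\le1-t\le(1-t/2)^2$, condition (1) implies
\begin{equation}\label{two}
\nu'[u\lra v]\ge t/2\qquad\text{and}\qquad\nu'[u\nlra v]\le2\eta.
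\end{equation}

\medbreak
\emph{Step 3: One route dominates.} Let $Z$ be the union of the collars of the cells $A(z_i,R)$, and let $Y=\emptyset$. By \eqref{collar}, Lemma~\ref{Ltwo} applies to $\nu'$. With $s=\sum_\rho\nu'[T_\rho\cap\Gamma]\ge t/2-\delta$, it gives
\[
s^2\le s\max_\rho\nu'[T_\rho\cap\Gamma]+4\delta.
\]
So some route $\rho$ satisfies $\nu'[T_\rho\cap\Gamma]\ge s-4\delta/s\ge t/4$.

On $\Gamma$, the open paths from $u$ to $v$ meet every box $\Lambda_{2R-1}(z_i)$. Lemma~\ref{Lcell} thus provides entries $y_i^\pm\in A^\pm(z_i,R)$ of $\rho$ such that, on $T_\rho$, every open path from $u$ to $v$ is \emph{conforming}. By this we mean that for each $i$, it has a subpath from $y_i^+$ to $y_i^-$ in $A(z_i,R)$. Define the events
\begin{gather*}
F=\bigcap_{i\le k}\{y_i^+\lra y_i^-\text{ in }A(z_i,R)\},\qquad O_\rho=\{\text{some open path from $u$ to $v$ has route }\rho\},\\
F'=\{\text{some open path from $u$ to $v$ is not conforming}\}.
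\end{gather*}
They are increasing functions of the edges that are random under $\nu'$.

Put $x=k\eta/8$. Since $T_\rho\subset F$, independence and (3) give
\[
t/4\le\nu'[F]\le\prod_iW(z_i,R)\le e^{-x}.
\]
Since $T_\rho\subset O_\rho$ and $O_\rho\cap F'\subset\Gamma^c$, Harris' inequality gives $\nu'[F']\le4\delta/t\le1/2$. Finally, $\{u\lra v\}\subset F\cup F'$. By \eqref{two} and Harris' inequality again,
\[
2\eta\ge(1-\nu'[F])(1-\nu'[F'])\ge\frac{1-e^{-x}}2\ge\frac{xe^{-x}}2\ge\frac{k\eta t}{64}.
\]
This contradicts $k>128/t$.
\end{proof}

\subsection{Connections cannot be too reliable}

\begin{lemma}\label{Lbase}
Let $R$ be a scale, $t>0$ and $\eta\le1/2$. If $\ell(R,9R)\le t/4$ and $P[W(R)\ge1-\eta]\ge t$, then $\eta\ge cR^{-d}$.
\end{lemma}

\begin{proof}
Take $\nu$, $u$ and $v$ as in \eqref{probe}, with $r=R$. With $\nu$-probability at least $1/4$, the points $u$ and $v$ are in the same thin cluster. By Lemma~\ref{Ljoints}, some vertex $w$ with $5R<|w|<6R$ then separates them. So there is a deterministic such $w$ for which the event that no open path from $u$ to $v$ avoids $w$ has probability at least $cR^{-d}$. This event does not depend on the $2d$ edges at $w$, all of which are in the gap. If it holds and these edges are closed, then $u\nlra v$. Hence $\eta\ge c(1-p_c)^{2d}R^{-d}$.
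\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $t$ and $\eps$ from Lemma~\ref{Ldich} with $\beta=1/4$, and then $K$ and $\eps_0$ from Lemma~\ref{Lzoom}. Choose $\alpha\in(0,1)$ with $\alpha d<(1-\alpha)/\log_2K$.

Let $M$ be large, and suppose that alternative (ii) holds at a scale $R\in[M^{1/2},M]$. Let $j$ be maximal with $S:=R/K^j\ge R^\alpha$. Assume that $q(n)\le\eps'$ for all $n\in[R^\alpha,18R]$. If $\eps'=\eps'(d)$ is small enough, then Lemma~\ref{Lcount} gives
\[
\ell(R',9KR')\le\min(\eps_0,t/4)\qquad\text{for }R'=R/K,\dots,R/K^j.
\]
Starting from $\eta=1-t$ and applying Lemma~\ref{Lzoom} $j$ times, we get $P[W(S)\ge1-2^{-j}]\ge t$. Lemma~\ref{Lbase} and the maximality of $j$ then give
\[
c(KR^\alpha)^{-d}\le2^{-j}\le2R^{-(1-\alpha)/\log_2K},
\]
which is false for large $R$.

So, under either alternative, $q(n)\ge\min(\eps,\eps')$ for some $n\in[M^{\alpha/2},128M]$. Take $M=N^{2/\alpha}$.
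\end{proof}

\section{Proof of Theorem~\ref{main2} using translations}\label{Strans}

Zooming in costs a power of $R$. The next lemma costs only logarithms. In this section, $R$ is a large scale and
\[
r=\lfloor R/(\log R)^3\rfloor,\qquad k=\lfloor(\log R)^2\rfloor.
\]

\begin{lemma}\label{Ltrans}
Fix $t\in(0,1/2]$. For all large scales $R$, if $P[W(R)\ge t]\ge t$, then $\ell(r,10R)>(\log R)^{-5}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main2} using Lemma~\ref{Ltrans}]
Suppose that alternative (ii) of Lemma~\ref{Ldich} holds at the scale $R$. Lemmas~\ref{Ltrans} and~\ref{Lcount} then show that $q(n)\ge(\log R)^{-3d-6}$ for some $n\in[r,20R]$. So, for large $M$ and under either alternative, $q(n)\ge(\log M)^{-3d-6}$ for some $n\in[M^{1-3\beta},128M]$. Take $M=N/128$, and recall that $\beta$ is arbitrarily small.
\end{proof}

To prove Lemma~\ref{Ltrans}, we turn a likely connection into a rule that picks one point in each of many parallel slabs. Each point depends only on the configuration near its slab, and yet the points often lie on one open path. We then translate the rule parallel to the slabs. There are many more translates than paths, so the translates have to merge. In the absence of loops, this turns out to be incompatible with the independence of the slabs.

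\subsection{Threads}

\begin{lemma}\label{Lthread}
For every $t\in(0,1/2]$, there is $a\in(0,1)$ such that the following holds for all large scales $R$. Suppose that $P[W(R)\ge t]\ge t$ and $\ell(r,10R)\le(\log R)^{-5}$. Then there exist integers $h_j=h_0+4rj$ and random points $X_1,\dots,X_{2k}\in\Lambda_{9R}$ with the two properties below, where $H_j=\{x:h_j\le x_1\le h_j+r\}$.
\begin{enumerate}
\item[(a)] $X_j$ is a function of the edges inside $\{h_j-r<x_1<h_j+2r\}$.
\item[(b)] With probability at least $3a$, there is a \emph{thread}. This is an open path $\pi\subset\Lambda_{6R}$ from $X_1\in H_1$ to $X_{2k}\in H_{2k}$ that visits $X_2,\dots,X_{2k-1}$ in this order, such that $X_j$ is the first $r$-joint of $\pi$ in $H_j$ when $2\le j\le k$, and the last one when $k<j<2k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\sigma$, $\nu$, $u$ and $v$ as in \eqref{probe} with $w=t$, and work in $U=A(0,R)$. When $u$ and $v$ are in the same thin cluster, we call the ordered list of all the joints between them the \emph{skeleton}. By Lemma~\ref{Ljoints}(b), the pieces into which the skeleton cuts an open path from $u$ to $v$ have diameter less than $r$.

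Put $s=R/64$, and note that $kr=o(s)$. Every path from $u$ to $v$ meets the sphere $\{|x|=11R/2\}$. By a union bound, there exist $z_0$ on this sphere and $z_1$ with $|z_1-z_0|=20s$ such that the following increasing event $I$ satisfies $\nu[I]\ge ct$: some open path from $u$ to $v$ has a subpath in $\Lambda_{20s}(z_0)$ that goes from $\Lambda_s(z_0)$ to $\Lambda_s(z_1)$. Applying a symmetry of the lattice, we may assume that the first coordinate of $z_1-z_0$ is $20s$. Let $h_0$ be the first coordinate of $z_0$ plus $5s$, and write
\[
B_i=\Lambda_{is}(z_0)\cup\Lambda_{is}(z_1),\qquad Q_i=\Lambda_{is}(z_0).
\]
The slabs in (a) lie strictly between the two boxes of $B_4$. All edges inside $Q_{26}$ are in the gap.

Let $\omega$ and $\omega^*$ be independent critical configurations on $\Z^d$. We define three configurations $\omega^0,\omega^1,\omega^2$ in $U$. They are equal to $\sigma$ off the gap and to $\omega$ on the gap, with two exceptions: $\omega^0$ uses $\omega^*$ inside $Q_{23}$, and $\omega^1$ uses $\omega^*$ inside $B_3$. Each of them has law $\nu$. Let
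\[
Z_1=B_2\cup(U\setminus Q_{24}),\qquad Z_2=U\setminus B_4.
\]
Then $\omega^0$ and $\omega^1$ agree inside $Z_1^{(r)}$, while $\omega^1$ and $\omega^2$ agree inside $Z_2^{(r)}$.

We now define the points, using the predicted routes of Lemma~\ref{Lpredict} for $\nu$. If a choice below is impossible, we use the origin instead. In $\hat\rho_{Q_{21}}(\omega^0)$, choose by a fixed rule an entry $y\in\Lambda_{2s}(z_0)$ and a later entry $y'\in\Lambda_{2s}(z_1)$ such that all entries from $y$ to $y'$ lie in $Q_{20}$. This pair is a function of $\omega^*$. In the list $\hat\rho_{B_2\cup(H_j\cap U)}(\omega^1)$, let $X_j$ be the first entry in $H_j$ after $y$ if $j\le k$, and the last entry in $H_j$ before $y'$ if $j>k$. For each fixed $\omega^*$, these functions of $\omega$ satisfy (a).

Consider the event that all of the following hold:
\begin{itemize}
\item $\omega^0\in I$, and $u\lra v$ in both $\omega^1$ and $\omega^2$;
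\item the cluster of $u$ is thin in all three configurations;
\item the predicted routes are the true ones for $Q_{21}$ and $Z_1$ in $\omega^0$, for $Z_1$, $Z_2$ and all the sets $B_2\cup(H_j\cap U)$ in $\omega^1$, and for $Z_2$ in $\omega^2$.
\end{itemize}
By Harris' inequality, the first item has probability at least $ct^3$. By \eqref{probe} and Lemma~\ref{Lpredict}, the other two remove a probability of at most
\[
3t^{-1}(\log R)^{-5}+2(2k+5)\,t^{-1/2}(\log R)^{-5/2}=o(1).
\]
So the event has probability at least $3a$ for some $a=a(t,d)>0$. Fix a value of $\omega^*$ for which its conditional probability is at least $3a$. It remains to check that on this event, $\omega$ contains a thread.

Since $\omega^0\in I$, the choice of $y$ and $y'$ is possible. The steps of the skeleton are shorter than $r$, so the whole skeleton of $\omega^0$ stays in $Q_{20}$ between $y$ and $y'$. The configurations $\omega^0$ and $\omega^1$ have the same $Z_1$-route. Hence the skeleton of $\omega^1$ also visits $y$ and then $y'$, and it stays in $Q_{24}$ in between. It cannot jump over any $H_j$, so it visits $X_1,\dots,X_{2k}$ in this order between $y$ and $y'$.

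The configurations $\omega^1$ and $\omega^2$ have the same $Z_2$-route, and $B_4\subset Q_{24}$. Hence the skeleton of $\omega^2$ visits $X_1,\dots,X_{2k}$ in this order, with the required first and last visit properties, and it stays in $Q_{24}$ between $X_1$ and $X_{2k}$. The corresponding part $\pi$ of an $\omega^2$-open path stays in $Q_{25}$. Since $\omega^2=\omega$ inside $Q_{26}$, the path $\pi$ is open in $\omega$ and has the same joints there.
\end{proof}

\subsection{Independent partitions cannot keep merging}

Let $\LL=\{0\}\times\Z^{d-1}$ and $\Sigma=\LL\cap\Lambda_R$. The next lemma does not involve percolation.

\begin{lemma}\label{Lmerge}
For every $a\in(0,1)$, there is $C_1=C_1(a,d)$ with the following property. Let $f_1,\dots,f_n$ be independent random maps from $\LL$ to $\Z^d$ such that $|f_j(z)-z|\le9R$ for all $z$, and such that
\[
\delta_j(y):=P[f_j(z)\ne f_j(z+y)]
\]
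does not depend on $z$. Let $S$ be a random subset of $\Sigma$, not necessarily independent of these maps, with
\[
E[\#S]\ge a\,\#\Sigma\qquad\text{and}\qquad E[\#f_1(S)]\le\#\Sigma/C_1.
\]
Suppose that for all $z,z'\in S$ and $i<j$, the equality $f_i(z)=f_i(z')$ implies $f_j(z)=f_j(z')$. Then $n\le C_1\log R$.
\end{lemma}

\begin{proof}
Put $s_0=512/a^3$ and $\lambda=\log(32/a^2)$. Choose integers $l\ge2048\cdot19^d/a^3$ and $b\ge8l\lambda/a$. Call a pair $(i,s)$ \emph{good} if there is a random $S'\subset S$ with
\[
E[\#S']\ge a\,\#\Sigma/2\qquad\text{and}\qquad E[\#f_i(S')]\le\#\Sigma/s.
\]
The pair $(1,s_0)$ is good if $C_1\ge s_0$. Every good pair satisfies $s\le2\#\Sigma/a$, because $P[S'\ne\emptyset]\ge a/2$. So it suffices to show that if $(i,s)$ is good, with $s\ge s_0$ and $i+b\le n$, then $(j,2s)$ is good for some $j\in(i,i+b]$.

Partition $\Sigma$ into classes according to the value of $f_i$. Call a class \emph{big} if it has at least $as/4$ points. The expected number of points of $S'$ in classes that are not big is at most $a\,\#\Sigma/4$. So the expected number of points of $S$ in big classes is at least $a\,\#\Sigma/4$. Using additional independent randomness, choose $\zeta$ uniformly in $\Sigma$ and $\zeta'$ uniformly in the class of $\zeta$. Let $B$ be the event that this class is big. By Cauchy--Schwarz,
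\[
P[B,\ \zeta\in S,\ \zeta'\in S]=E\Big[\sum_{\mathcal C\text{ big}}\frac{(\#(\mathcal C\cap S))^2}{\#\mathcal C\ \#\Sigma}\Big]\ge\frac{a^2}{16}.
\]
On this event, $f_j(\zeta)=f_j(\zeta')$ for all $j>i$. These maps are independent of $(\zeta,\zeta',1_B)$, so
\[
E[1_B\,g(\zeta'-\zeta)]\ge\frac{a^2}{16},\qquad\text{where }g(y)=\prod_{j=i+1}^{i+b}(1-\delta_j(y)).
\]
Let $T=\{y\in\LL:g(y)\ge a^2/32\}$, which is a finite set. Then
\[
\frac{a^2}{32}\le P[B,\ \zeta'-\zeta\in T]\le\frac{\#T}{as/4},
\]
so $\#T\ge a^3s/128$.

For $y\in T$ we have $\sum_{j=i+1}^{i+b}\delta_j(y)\le\lambda$, so at least half of these $b$ terms are at most $2\lambda/b$. Hence there is $j\in(i,i+b]$ such that $T'=\{y\in T:\delta_j(y)\le2\lambda/b\}$ has at least $a^3s/256\ge2$ elements.

Let $T''=T'+\dots+T'$, with $l$ summands. Nonempty finite subsets of $\LL$ satisfy $\#(F+F')\ge\#F+\#F'-1$, as one sees using the lexicographic order. Therefore
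\[
\#T''\ge l(\#T'-1)\ge la^3s/512\ge4\cdot19^ds.
\]
The function $\delta_j$ is subadditive, so $\delta_j\le2l\lambda/b\le a/4$ on $T''$. Fix $z\in\Sigma$. By Markov's inequality, with probability at least $1-a/2$, the map $f_j$ takes the value $f_j(z)$ on at least half of $z+T''$, and hence on at least $2\cdot19^ds$ points.

Let $S''$ be the set of $z\in S$ for which this happens. Then $E[\#S'']\ge a\,\#\Sigma/2$. The level sets of $f_j$ that meet $\Sigma$ are disjoint subsets of $\LL\cap\Lambda_{19R}$, which has at most $19^d\,\#\Sigma$ points. Thus $\#f_j(S'')\le\#\Sigma/(2s)$, and $(j,2s)$ is good.
\end{proof}

\subsection{Threads in a forest}

\begin{proof}[Proof of Lemma~\ref{Ltrans}]
Suppose that the conclusion fails for a large scale $R$, and apply Lemma~\ref{Lthread}. For $z\in\LL$, let $X_j(z)$ be $z$ plus the value of $X_j$ on the configuration translated by $-z$. The maps $X_j(\cdot)$ are independent, since they depend on disjoint slabs. They satisfy $|X_j(z)-z|\le9R$, and $P[X_j(z)\ne X_j(z+y)]$ does not depend on $z$. For each $z\in\Sigma$, with probability at least $3a$, there is a thread $\pi_z\subset\Lambda_{7R}$ through the points $X_j(z)$.

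Consider percolation in $\Lambda_{10R}$. With probability $1-o(1)$ all its clusters are thin, and we work on this event. Call the least vertex of each cluster its \emph{root}. For a vertex $x$, let $F_j(x)$ be the first joint in $H_j$ of an open path from $x$ to its root, if there is one. By Lemma~\ref{Ljoints}(a), this does not depend on the path.

Suppose that $\pi_z$ exists. Let $\mathcal C$ consist of $X_k(z)$ and of the vertices that can be reached from $X_1(z)$ without using $X_k(z)$. Let $\mathcal C'$ consist of $X_{k+1}(z)$ and of the vertices that can be reached from $X_{2k}(z)$ without using $X_{k+1}(z)$. Every open path from $X_1(z)$ to $X_{2k}(z)$ visits $X_k(z)$ and later $X_{k+1}(z)$, so $\mathcal C$ and $\mathcal C'$ are disjoint. The root therefore lies outside at least one of them.

Let $S$ be the set of $z\in\Sigma$ for which $\pi_z$ exists and the root is not in $\mathcal C$. Define $\tilde S$ in the same way with $\mathcal C'$. Both sets are declared empty if some cluster is not thin. For large $R$, one of them has expected size at least $a\,\#\Sigma$. We assume that it is $S$; the other case is identical after reversing the threads and the order of the slabs.

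Let $z\in S$. Follow $\pi_z$ up to $X_k(z)$, and continue along an open path to the root. The continuation does not return to $\mathcal C$, so this gives a path. The point $X_k(z)$ is a joint of this path, because it separates $X_1(z)$ from the root. Consequently,
\begin{equation}\label{ancestor}
X_j(z)=F_j(x)\quad\text{for }2\le j\le k\text{ and every $x$ that precedes $X_j(z)$ on }\pi_z.
\end{equation}
The functions $F_j$ do not depend on $z$. So, for $z,z'\in S$ and $i<j\le k$, the equality $X_i(z)=X_i(z')$ implies $X_j(z)=X_j(z')$.

Next, apply \eqref{ancestor} with $j=2$ to the first vertex $x$ of $\pi_z$ on the hyperplane $\{x_1=h_1+2r\}$. This vertex lies in $\Lambda_{7R}$, and it is connected to distance $r$ in the half-space $\{x_1\le h_1+2r\}$. By Lemma~\ref{Lbgn}, the expected number of such vertices is $o(R^{d-1})$. Hence $E[\#X_2(S)]=o(\#\Sigma)$.

For large $R$, Lemma~\ref{Lmerge} therefore applies to $X_2,\dots,X_k$, and it gives $k-1\le C_1\log R$. This contradicts $k=\lfloor(\log R)^2\rfloor$.
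\end{proof}

\section{Further results about the loops}\label{Sfurther}

\subsection{The largest loop and loops in a half-space}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{main1}, there is a sequence $(n_i)$ with $q(n_i)\ge c$ and $n_{i+1}\ge4n_i$. The boxes $\Lambda_{n_i}((2n_i,0,\dots,0))\subset\Lambda_{3n_i}$ are disjoint, so the first claim in (a) follows from the second Borel--Cantelli lemma.

For the second claim, fix $\beta\in(0,1/2)$. For large $N$, Theorem~\ref{main2} gives $n\in[N^{1-2\beta},N^{1-\beta}]$ with $q(n)\ge(\log N)^{-3d-6}$. Since $\Lambda_N$ contains at least $cN^\beta$ disjoint translates of $\Lambda_n$,
\[
P[\Delta_N<N^{1-2\beta}]\le\exp\big(-cN^\beta(\log N)^{-3d-6}\big),
\]
which is summable in $N$.

For (b), let $N$ be a fixed large multiple of $n_i$, and use the independence of the disjoint translates of $\Lambda_{n_i}$ in $\Lambda_N$.

For (c), we look at a point of the loop with least first coordinate, as in \cite{CW}. By a union bound, the probability in question is at least $P[\Delta_N\ge n]/\#\Lambda_N$ for every $N$. Take $N=\lceil n^{1+\beta}\rceil$ with $\beta>0$ arbitrary for the first bound, and $N=n=n_i$ for the second.
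\end{proof}

\subsection{All scales when crossing probabilities are bounded}

Below six dimensions, crossing probabilities are expected to stay bounded away from one (see \cite{BCKS}). Under this assumption, the same lemmas give macroscopic loops at every scale.

\begin{proposition}
Suppose that $P[\partial\Lambda_{5R}\lra\partial\Lambda_{6R}]\le1-\eta_0$ for some $\eta_0>0$ and all scales $R$. Then there is $a>0$ such that $P[\Delta_N\ge aN]\ge a$ for all large $N$.
\end{proposition}

\begin{proof}
It suffices to consider scales $N$. The assumption gives $W(R)\le1-\eta_0$, and also $m(N)\le1/\eta_0$ by the BK inequality. At $p_c$, the probability of crossing an annulus of fixed shape is bounded from below, by the renormalization argument recalled in the introduction \cite[Chapter 5]{K}. So $m(N)\ge c$, and the left-hand side in Lemma~\ref{Lmain} is at least a constant $c'>0$.

Fix $t\le1/2$ with $C_0t\le16^{-2d}$, then $J$ with $C_0(C_0t)^J/\eta_0\le c'/2$, and $j_0$ with $2^{-j_0}<\eta_0$. Let $K$ be given by Lemma~\ref{Lzoom}. Suppose that $q(n)\le\eps$ for all $n\in[16^{-J}K^{-j_0}N,128N]$. If $\eps$ is small, then $j_0$ applications of Lemma~\ref{Lzoom} show that $P[W(R_j)\ge t]<t$ for all $j<J$. Lemmas~\ref{Lmain} and~\ref{Lcount} then give $c'/2\le C\eps$, which is false for small $\eps$. So $q(n)>\eps$ for some $n$ in this interval, whose endpoints have a bounded ratio.
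\end{proof}

\subsection{What remains open}

We expect that $\liminf_nq(n)>0$ in every dimension. The method above needs a long range of scales because we have only a polynomial bound on the number of crossing clusters, and because a likely connection is excluded only by looking at smaller scales.

Two further parts of the high-dimensional picture of \cite{CW} are not addressed here. One is the tightness of the number of large loop-clusters. The other is the shape of the loops: we control only their diameter, and we have not shown that they wind around a macroscopic obstacle.

\end{document}
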